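# The Approximability of Cost-Distance Steiner Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cost-distance problem asks for a rooted Steiner tree that minimizes its cost plus the weighted lengths of its root–terminal paths. For $k$ terminals, the best known approximation ratio has been $O(\log k)$ since the problem was introduced in 2000, and the best hardness bound has been $\Omega(\log\log k)$. We show that, under the randomized Exponential Time Hypothesis, the best ratio achievable in quasi-polynomial time is
$$\Theta\!\left(\frac{\log k\cdot\log\log\log k}{(\log\log k)^2}\right).$$
We also give the first polynomial-time $o(\log k)$-approximation, which is within a factor $O(\log\log k)$ of this bound. The same results hold for the priority Steiner tree problem.

## 1. Introduction

An instance of **Cost-Distance** consists of a connected undirected graph $G=(V,E)$ on $n$ vertices, edge costs $c\ge0$, edge lengths $\ell\ge0$, a root $r$, and a set $T\subseteq V\setminus\{r\}$ of $k$ terminals with weights $w_t\ge0$. All numbers are rational. We seek a tree $F$ containing $T\cup\{r\}$ that minimizes
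$$\operatorname{val}(F)=c(F)+\sum_{t\in T}w_t\,\ell_F(r,t),$$
where $\ell_F$ denotes distance in $F$. This is the standard form of single-sink non-uniform buy-at-bulk network design. It also arises in timing-constrained chip routing [15].

In **Priority Steiner Tree**, every edge and every terminal has a level. A terminal of level $j$ must be joined to $r$ by edges of level at most $j$, and the total cost is minimized. This problem reduces to Cost-Distance with the same $k$ [17].

### Previous results

The uniform case $\ell=c$ has constant-factor approximations. Held and Spitzley [16] obtained $2.15$, later improved to $2.05$ [8] and $2.041$ [19]. For the general problem, the known bounds were exponentially far apart.

* Meyerson, Munagala and Plotkin [17] gave an $O(\log k)$-approximation, derandomized by Chekuri, Khanna and Naor [5]. No asymptotically better ratio in terms of $k$ was known even for Priority Steiner Tree [4, 21].
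* Chuzhoy, Gupta, Naor and Sinha [6] proved $\Omega(\log\log n)$ hardness for both problems, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log\log n)})$.

Narrowing this gap is posed as an open problem in, for example, [21]. For the more general multicommodity problem with edge costs, Andrews [2] proved $\log^{1/2-\varepsilon}n$ hardness unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\operatorname{polylog}n})$. For that problem, Gholami and Hajiaghayi [10] recently gave an $O((\log k/\log\log k)^2)$-approximation and an $\Omega(\log k/\log\log k)$ integrality gap.

### New results

Put
$$\rho(k)=\frac{\log k\cdot\log\log\log k}{(\log\log k)^2}.$$
Algorithms are randomized, and approximation ratios refer to the expected value of the output.

**Theorem 1 (algorithms).** *Cost-Distance, and hence Priority Steiner Tree, has*

*(a) an $O(\rho(k))$-approximation in quasi-polynomial time;*

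*(b) for every integer $16\le q\le k$, an $O(\log k\cdot\log\log q/\log q)$-approximation in time $2^{O(q)}$ times a polynomial in the input size.*

*In particular, $q=\lceil\log k\rceil$ gives the ratio $O(\log k\cdot\log\log\log k/\log\log k)$ in polynomial time.*

**Theorem 2 (hardness).** *The following hold for Cost-Distance, even with unit weights, and for Priority Steiner Tree.*

*(a) Suppose that for some $\varepsilon_0>0$, 3SAT on inputs of size $m$ has no bounded-error algorithm with running time $O(2^{m^{\varepsilon_0}})$. Then no quasi-polynomial-time algorithm has ratio $o(\rho(k))$, and none has ratio $o(\rho(n)/\log\log n)$.*

*(b) Suppose that $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(n^{\operatorname{polylog}n})$. Then no quasi-polynomial-time algorithm has ratio $O(\log^{1-\varepsilon}n)$, for any $\varepsilon>0$.*

The assumption in (a) follows from the randomized Exponential Time Hypothesis. Theorems 1(a) and 2(a) together give the tight bound in the abstract. There are two further consequences.

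First, Theorem 2(b) raises the exponent in Andrews' multicommodity bound from $1/2$ to $1$, with BPTIME in place of ZPTIME.

Second, Theorem 1(b) with $q=\lceil k^\varepsilon\rceil$ gives the ratio $O_\varepsilon(\log\log k)$ in time $2^{O(k^\varepsilon)}$ times a polynomial. So, under the assumption in 2(a), no polynomial-time reduction from 3SAT can give $\omega(\log\log k)$ hardness. A superpolynomial reduction such as ours is necessary.

### Ideas and their origins

Both proofs involve about $h=\log k/\log\log k$ scales. A solution bought for scale $i$ also serves a terminal of a finer scale $j$, with probability about $1/(j-i)$. If we spend $x\cdot\mathrm{OPT}$ on each scale, the harmonic sum leaves a fraction $h^{-\Theta(x)}$ of every scale unserved. The total cost is then about $h(x+h^{-\Theta(x)})\mathrm{OPT}$. Its minimum has order $(h\log\log h/\log h)\mathrm{OPT}$, which is $\Theta(\rho(k))\mathrm{OPT}$.

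The reduction lets many levels of terminals share the same edges, as in [6]. It combines this with a recursive composition of Label Cover in the style of Halperin and Krauthgamer [14]. The new analytic step is Lemma 5, which handles solutions that buy at all scales at once.

The algorithms order terminals by estimated root distance, as in [5]. They use color coding [1], a tree of recursive decompositions in the spirit of [11, 12], and Garg–Konjevod–Ravi rounding [9].

Sections 2 and 3 are independent and reuse some letters. We write $\log$ for $\log_2$.

## 2. Hardness

### 2.1 Games

A Label Cover instance is a bipartite graph with edge set $E'$, a left alphabet $\Sigma$, a right alphabet $\Gamma$, and maps $\pi_e:\Sigma\to\Gamma$ for $e\in E'$. A labelling satisfies $e$ if $\pi_e$ maps the left label to the right label. The value is the largest fraction of edges that a labelling satisfies.

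We use the following known results. There is $c_0>0$ such that, for $m^{-c_0}\le\delta\le1/2$, 3SAT of size $m$ reduces to distinguishing value $1$ from value at most $\delta$. The reduction takes time polynomial in $m$ and its output size, and either of these parameter sets can be achieved.

* **(LC1)** $|E'|\le\operatorname{poly}(m/\delta)$ and $|\Sigma|,|\Gamma|\le\exp(\operatorname{poly}(1/\delta))$, by Moshkovitz and Raz [18].
* **(LC2)** $|E'|\le m^{O(\log(1/\delta))}$ and $|\Sigma|,|\Gamma|\le\operatorname{poly}(1/\delta)$, by the PCP theorem and parallel repetition [3, 20].

We pass to a standard symmetric form. A *game* has a question set $Q=Q_0\sqcup Q_1$ with $|Q_0|=|Q_1|$, and a distribution on *tests* $(u,v,\pi,\pi')$. Here $u$ is uniform on $Q_0$, $v$ is uniform on $Q_1$, and $\pi,\pi':\Sigma\to\Gamma$. A labelling $\sigma:Q\to\Sigma$ passes the test if $\pi(\sigma(u))=\pi'(\sigma(v))$. The value of the game is the largest passing probability.

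Given a Label Cover instance, let $Q_0,Q_1$ be copies of $E'$. To draw a test, choose a uniform edge $e=(x,z)$ and a uniform edge $e'=(x',z)$ at its right end. Let $u$ and $v$ be uniform edges at $x$ and $x'$, respectively, and put $\pi=\pi_e$, $\pi'=\pi_{e'}$.

Value $1$ is preserved: label each question with the label of its left end. Conversely, a labelling $\sigma$ of the game defines a random Label Cover labelling, in which $x$ gets $\sigma(u)$ and $z$ gets $\pi_{e'}(\sigma(v))$ for random $u,e',v$ as above. Its expected value is the passing probability of $\sigma$. So the value does not increase.

**Proposition 3.** *Let $h$ be a sufficiently large integer. Given a game, put*
$$N=6h^5\lceil\ln(|Q||\Sigma|)\rceil,\qquad b=2N|Q|,\qquad R=(b|\Sigma|)^h.$$
*In time polynomial in $R$ and the size of the game, one can construct a random unit-weight Cost-Distance instance for which, with probability at least $0.9$:*

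* *$b^h/12\le k\le b^{2h}$ and $n=O(R^2)$;*
* *if the game has value $1$, then $\mathrm{OPT}\le2$;*
* *if the game has value at most $1/(256h)$, then $\mathrm{OPT}\ge\dfrac{h\ln\ln h}{5000\ln h}$.*

*The same holds for Priority Steiner Tree.*

For large $h$, these parameters satisfy $N\ge6h^3\ln R$.

### 2.2 The construction

**The base graph.** A *link* is a graph with two distinguished ends. A link of depth $h$ is a single edge of cost $b^{-h}$ and length $0$. A link $z$ of depth $i<h$ is built as follows.

1. For each $u\in Q$ and $a\in\Sigma$, form the *chain* $(z,u,a)$ by joining $2N$ new links of depth $i+1$ in series.
2. For each $u$, join the $|\Sigma|$ chains $(z,u,a)$ in parallel.
3. Join the resulting $|Q|$ blocks in series.

We say that these chains have depth $i+1$, and call their links the *children* of $z$. The base graph is one link of depth $0$, and $r$ is one of its ends.

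The *slots* of a chain are the $N$ vertices between its first and second links, its third and fourth links, and so on. Each link of a chain has exactly one slot of that chain as an end. Different chains have different slots. Any slot in the interior of a depth-$j$ link belongs to a chain of depth greater than $j$.

**Random sets of chains.** For $1\le j\le h$, the *level-$j$ procedure* at a link $z$ of depth less than $j$ draws a test $(u,v,\pi,\pi')$ and a uniform function $f:\Gamma\to\{0,1\}$. It selects the chains
$$(z,u,a)\ \text{ with }f(\pi(a))=1,\qquad\text{and}\qquad(z,v,a)\ \text{ with }f(\pi'(a))=0.$$
If these chains have depth $j$, it outputs them. Otherwise it picks a uniform link in each selected chain and recurses there, independently for the different chains.

Each chain of $z$ is selected with probability $1/|Q|$. So, when started at the base graph, the procedure outputs any given depth-$j$ chain with probability $2Nb^{-j}$. Let $\operatorname{miss}_j(I)$ be the probability that this output is disjoint from a set $I$ of chains.

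**Terminals.** For each $j=1,\dots,h$, create $b^j/12$ terminals of level $j$. Each such terminal $t$ gets an independent output $S_t$ of the level-$j$ procedure. Put
$$w_j=(bh)^{h-j},\qquad \ell_j=h^{j-1}(bh)^{-h},\qquad\text{so that}\qquad w_j\ell_j=b^{-j}/h,\quad w_j\ell_{j+1}=b^{-j}.\tag{1}$$
Give $t$ the weight $w_j$. For each chain in $S_t$, join $t$ to a private slot of that chain by a *level-$j$ edge* of cost $0$ and length $\ell_j$. To ensure connectivity, also join $t$ to $r$ by an edge of cost $h$ and length $0$.

**Lemma 4.** *With probability at least $0.9$, both of the following hold.*

*(i) Each chain lies in at most $N$ of the sets $S_t$, so there are enough slots.*

*(ii) For every $j$ and every set $I$ of at most $hb^j/(2N)$ chains of depth $j$, at least a fraction $\operatorname{miss}_j(I)-1/h$ of the level-$j$ terminals have $S_t\cap I=\emptyset$.*

*Proof.* The number of sets containing a given chain is binomial with mean $N/6$. It reaches $N$ with probability at most $(e/6)^N\le2^{-N}$, and there are at most $R$ chains.

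By Hoeffding's inequality, (ii) fails for fixed $j$ and $I$ with probability at most $\exp(-b^j/(6h^2))$. The number of sets $I$ is at most $R^{hb^j/(2N)}\le\exp(b^j/(12h^2))$. Since $b\ge h^5$, the total failure probability tends to $0$ as $h\to\infty$. ∎

Assume (i) and (ii) from now on. For unit weights, move the weight of each level-$j$ terminal to $w_j$ new unit-weight terminals, attached to it by pendant edges of cost and length $0$. This changes no objective value. The total weight lies between $b^h/12$ and $(bh)^h\le b^{2h}$, which gives the size bounds in Proposition 3. We analyze the weighted instance.

### 2.3 Completeness

Suppose $\sigma$ passes every test. Call the base graph *honest*. If $z$ is honest, call the chains $(z,u,\sigma(u))$ and their links honest. The honest links of depth $h$ form a path from $r$ with $b^h$ edges. It has cost $1$ and length $0$, and it contains all slots of honest chains.

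At an honest link $z$, the procedure selects exactly one of $(z,u,\sigma(u))$ and $(z,v,\sigma(v))$. By induction, every $S_t$ contains an honest chain. So each level-$j$ terminal can be attached to the path by one level-$j$ edge. By (1), the resulting tree has value $1+1/12$.

### 2.4 Soundness

Let the game have value at most $1/(256h)$, and let $F$ be a solution of value $\nu<h$. Then $F$ contains no edge of cost $h$.

Call a link *open* if $F$ contains a path inside the link between its ends. For each open link $z$ of depth less than $h$, there is a labelling $\sigma_z$ such that all links of all chains $(z,u,\sigma_z(u))$ are open. Fix one such labelling, and call these chains and their links *inherited*. An open link that is not inherited is an *origin*. Put
$$x_i=b^{-i}\cdot\#\{\text{origins of depth }i\}.$$
Each open link of depth less than $h$ has exactly $b$ inherited children. Hence the number of open links of depth $i$ is $b^i(x_0+\dots+x_i)$. In particular,
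$$x_0+\dots+x_h=c(F)\le\nu.\tag{2}$$
Let $I_j$ be the set of inherited chains of depth $j$. Then $|I_j|\le|Q|\,b^{j-1}h=hb^j/(2N)$.

Consider a level-$j$ terminal $t$ with $S_t\cap I_j=\emptyset$, and its path to $r$ in $F$. There are two cases.

* The path contains an edge of level greater than $j$. Then $w_t\ell_F(r,t)\ge b^{-j}$ by (1).
* It contains no such edge. Then it goes to a private slot of $t$, enters one of the two depth-$j$ links at that slot, and must leave that link at its other end. This link is open and its chain is not inherited, so it is an origin. Different terminals give different origins.

Together with (2) and Lemma 4(ii), this yields
$$\nu\ \ge\ \frac1{12}\sum_{j=1}^h\Big(\operatorname{miss}_j(I_j)-\frac1h\Big).\tag{3}$$

**Lemma 5.** $\displaystyle\operatorname{miss}_j(I_j)\ge\exp\Big(-1200\sum_{i<j}\frac{x_i}{j-i}\Big).$

*Proof.* Define
$$g_1=2,\quad g_{s+1}=g_s-\frac{g_s^2}{400},\qquad A_1=1,\quad A_{s+1}=A_s\Big(1+\frac{g_s^2}{800}\Big).$$
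Since $1/g_{s+1}-1/g_s=1/(400-g_s)\in[1/400,1]$, we have $1/s\le g_s\le400/s$. Since $A_{s+1}\le A_s\exp((g_s-g_{s+1})/2)$, we have $1\le A_s\le3$.

Fix $j$, and write $|z|$ for the depth of $z$. For a link $z$ of depth $j-s$ with $s\ge1$, put
$$D(z)=\sum_y b^{|z|-|y|}\,g_{j-|y|},\qquad\Phi(z)=g_s\mathbf 1[z\text{ open}]+A_sD(z),$$
where $y$ ranges over the origins inside $z$ with $|z|<|y|<j$. Let $P(z)$ be the probability that the level-$j$ procedure started at $z$ outputs no chain of $I_j$. We prove by induction on $s$ that
$$P(z)\ge e^{-\Phi(z)}.\tag{4}$$
This suffices, because the base graph has $\Phi\le3\sum_{i<j}x_ig_{j-i}$.

*Base case $s=1$.* If $z$ is not open, none of its chains is inherited, so $P(z)=1$. If $z$ is open, $\sigma_z$ fails the test with probability at least $255/256$. Given failure, no inherited chain is selected with probability $1/4$. So $P(z)\ge e^{-2}$.

*Inductive step.* Let $z$ have depth $j-s-1$, and write $g=g_s$. Let $\varphi(u,a)$ be the average of $\Phi$ over the links of the chain $(z,u,a)$. Let $X$ be the sum of $\varphi$ over the chains selected at $z$. By induction, Jensen's inequality within each chain, and independence,
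$$P(z)\ge\mathbb E\,e^{-X}.$$
The mean $\mu=\mathbb EX$ equals $b^{-1}$ times the sum of $\Phi$ over the children of $z$. The open children are the origins among them together with $b\cdot\mathbf 1[z\text{ open}]$ inherited ones. Therefore
$$\mu\le g\,\mathbf 1[z\text{ open}]+A_sD(z).\tag{5}$$
Jensen's inequality always gives $\mathbb E e^{-X}\ge e^{-\mu}$. We claim that
$$\mathbb E\,e^{-X}\ge e^{-\mu+g^2/200}\qquad\text{if $z$ is open and }\mu\le4.\tag{6}$$

To prove (6), associate with a test $(u,v,\pi,\pi')$ the quantities
$$\gamma=\pi(\sigma_z(u)),\qquad\varphi(v)=\sum_a\varphi(v,a),\qquad\omega=\sum_{a:\,\pi'(a)=\gamma}\varphi(v,a).$$
We have $\mathbb E\varphi(v)\le2\mu\le8$, so $\Pr[\varphi(v)>32]\le1/4$.

Label $Q_0$ by $\sigma_z$, and give each $v\in Q_1$ a random label $a$ with probability proportional to $\varphi(v,a)$, or any label if $\varphi(v)=0$. The bound on the value of the game gives $\mathbb E[\omega/\varphi(v)]\le1/(256h)$, where $0/0=0$. Since $g\ge1/h$, we get $\Pr[\omega/\varphi(v)>g/64]\le1/4$. Hence $\omega\le g/2$ with probability at least $1/2$.

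Fix a test with $\omega\le g/2$. All links of the chain $(z,u,\sigma_z(u))$ are open, so $\varphi(u,\sigma_z(u))\ge g$. Changing $f(\gamma)$ from $0$ to $1$ therefore increases $X$ by at least $g-\omega\ge g/2$. So at least half of the functions $f$ give $|X-\mu|\ge g/4$. Overall, $\Pr[|X-\mu|\ge g/4]\ge1/4$.

The function $e^y-1-y$ is nonnegative, and it is at least $g^2/48$ when $|y|\ge g/4$, because $g\le2$. Thus $\mathbb Ee^{\mu-X}\ge1+g^2/192\ge e^{g^2/200}$. This proves (6).

Use (6) when it applies, and Jensen's inequality otherwise. In every case,
$$-\ln P(z)\le\Big(1+\frac{g^2}{800}\Big)\mu-\frac{g^2}{200}\mathbf 1[z\text{ open}].$$
By (5) and $g\le2$, the right side is at most $(g-g^2/400)\mathbf 1[z\text{ open}]+A_{s+1}D(z)=\Phi(z)$. This proves (4). ∎

By (3), Lemma 5, Jensen's inequality and (2),
$$12\nu+1\ \ge\ \sum_{j=1}^h\exp\Big(-1200\sum_{i<j}\frac{x_i}{j-i}\Big)\ \ge\ h\exp\Big(-\frac{1200\,\nu\,(1+\ln h)}{h}\Big).$$
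If $\nu\le h\ln\ln h/(5000\ln h)$, the right side is at least $h/\sqrt{\ln h}$. This is a contradiction for large $h$, which proves Proposition 3 for Cost-Distance.

For Priority Steiner Tree, use the same graph without the pendant edges. Give level $0$ to the base edges and the edges of cost $h$. Completeness is unchanged. In the soundness proof, the first of the two cases before (3) cannot occur, and the rest is the same. ∎

### 2.5 Proof of Theorem 2

Take $\delta=1/(256h)$. By Proposition 3 and Markov's inequality, an algorithm whose ratio on the constructed instances is $o(h\log\log h/\log h)$ decides 3SAT with bounded error.

(a) Let $h=\lceil m^\zeta\rceil$ for a small constant $\zeta>0$.

With (LC1), we have $b=m^{O(1)}$, so $\log k=O_\zeta(h\log h)$ and $\rho(k)=O_\zeta(h\log\log h/\log h)$.

With (LC2), we have $\log n=O_\zeta(h\log^2h)$, so $\rho(n)/\log\log n=O_\zeta(h\log\log h/\log h)$.

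In both cases $\log R\le m^{O(\zeta)}$. The reduction followed by a quasi-polynomial algorithm thus takes time $\exp(m^{O(\zeta)})$. For small $\zeta$, this contradicts the assumption.

(b) Use (LC2) with $h=\lceil\log^Cm\rceil$. The reduction takes quasi-polynomial time, and $\log n=O(h\log h\log m)=O(h^{1+2/C})$. For $C\ge2/\varepsilon$, we get $\log^{1-\varepsilon}n=o(h/\log h)$. ∎

## 3. Algorithms

Let $U_0$ be the sum over $t$ of the $r$–$t$ distance under $c+w_t\ell$. The union of these shortest paths gives a solution of value at most $U_0\le k\cdot\mathrm{OPT}$. We may therefore assume that $k$ is large and that $U_0>0$. By trying $O(\log k)$ values, we may also assume that we know $U$ with $\mathrm{OPT}\le U\le2\,\mathrm{OPT}$.

Rescale lengths and weights so that $\ell$ is integral. Fix an optimal tree $F^*$ for the analysis. It suffices to buy a subgraph connecting $T$ to $r$, since a shortest-path tree in it is no worse.

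### 3.1 Deadlines, parents and windows

**Deadlines.** Let $\mathcal L=\{0,1,2,4,\dots,2^A\}$, where $A\ge0$ is least with $2^A\ge\ell(E)$. A *deadline vector* is any $L\in\mathcal L^T$ with $L_t\ge\ell_G(r,t)$ for all $t$.

Let $L^*_t$ be the least element of $\mathcal L$ that is at least $\ell_{F^*}(r,t)$. Then $\sum_tw_tL^*_t\le2U$. Let
$$T^\circ=\{t\in T:L_t\ge L_t^*\}$$
be the set of terminals that meet their deadlines in $F^*$. The algorithm does not know this set. Except in Section 3.3, $L$ is fixed.

**Parents.** Choose a uniformly random bijection $\operatorname{rk}:T\to\{1,\dots,k\}$. Order $T\cup\{r\}$ with $r$ first, then by increasing deadline, breaking ties by increasing rank. The words *first*, *last* and *precedes* refer to this order.

For $\lambda\ge2$, call $s$ a *$\lambda$-parent* of the terminal $t$ if
$$s=r,\qquad\text{or}\quad L_s<L_t,\qquad\text{or}\quad L_s=L_t\ \text{ and }\ \lambda\operatorname{rk}(s)\le\operatorname{rk}(t).$$
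If a set $W$ contains a $\lambda$-parent of $t$, then the first element of $W$ is a $\lambda$-parent of $t$. A *$\lambda$-orphan of $W$* is a terminal in $W$ with no $\lambda$-parent in $W$.

**Lemma 6.** *A fixed set $W\subseteq T\cup\{r\}$ has at most $2\lambda$ $\lambda$-orphans in expectation.*

*Proof.* Only the terminals of least deadline in $W$ can be orphans. Say there are $j$ of them. Their least rank $\mu$ has mean $(k+1)/(j+1)$. Given $\mu$, each of the other $j-1$ ranks is uniform on $\{\mu+1,\dots,k\}$, so it is below $\lambda\mu$ with probability at most $\lambda\mu/k$. The expected number of orphans is therefore at most $1+\lambda\frac{(j-1)(k+1)}{k(j+1)}\le1+\lambda$. ∎

**The state graph.** The *labels* are $0$ and the numbers $(1+1/n)^i\le6\cdot2^A$ for integers $i\ge0$. A *state* $(v,d)$ consists of a vertex and a label. For each edge $uv$, in both directions, the state graph has an arc of cost $c(uv)$ from $(u,d)$ to $(v,d')$. Here $d'$ is the least label that is at least $d+\ell(uv)$, if one exists. This digraph has polynomial size. A simple path of length $x$ in $G$ lifts to a path that starts with label $0$ and ends with a label at most $3x$.

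The state $(t,d)$ *serves* $t$ if $d\le6L_t$. An arc set $H$ *serves $t$ from $s$* if it contains a path from $(s,0)$ to a state serving $t$. In that case the projection of $H$ to $G$, which costs at most $c(H)$, contains an $s$–$t$ path of length at most $6L_t$.

**Windows.** These are used only in the analysis. List $T^\circ\cup\{r\}$ in depth-first order of $F^*$. For an integer $B\ge2$ and $i\ge0$, cut the list into consecutive blocks of $B^i$ elements, the final block possibly shorter. These blocks are the *$i$-windows*. They do not depend on the ranks. For $i\ge h:=\lceil\log_B(k+1)\rceil$ there is only one.

Let $c(W)$ be the cost of the smallest subtree of $F^*$ containing $W$. The $i$-windows occupy disjoint stretches of the depth-first tour, so
$$\sum_{W\text{ an }i\text{-window}}c(W)\le2U\qquad\text{for every }i.\tag{7}$$
Let $s_W$ be the first element of the window $W$. For each terminal $t\in W$ we have $\ell_{F^*}(s_W,t)\le\ell_{F^*}(r,s_W)+\ell_{F^*}(r,t)\le2L_t$. Lifting the subtree to the state graph shows:
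$$\text{some arc set of cost }c(W)\text{ serves all terminals of }W\text{ from }s_W.\tag{8}$$

Given $B$ and $\lambda$, and $t\in T^\circ$, let $i(t)$ be the least $i$ such that the $i$-window of $t$ contains a $\lambda$-parent of $t$. Then $1\le i(t)\le h$, and $t$ is a $\lambda$-orphan of its $(i(t)-1)$-window. An $i$-window $W$ contains at most $B^\delta$ of the $(i-\delta)$-windows. So Lemma 6 gives, for each integer $\delta\ge1$,
$$\mathbb E\,\#\{t\in W:\ i(t)=i-\delta+1\}\le2\lambda B^\delta.\tag{9}$$
Moreover, $s_W$ is a $\lambda$-parent of every terminal counted in (9).

**Fallback paths.** The *fallback path* of $t$ is a cheapest path serving $t$ from some $2$-parent of $t$. It exists because $r$ is such a parent, and it is computable in polynomial time. Let $\pi_t$ be its cost.

Take $B=\lambda=2$. By (8), each $t\in T^\circ$ has $\pi_t\le c(W)$, where $W$ is its $i(t)$-window. Applying (9) with $\delta=1$, and then (7), gives
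$$\mathbb E\sum_{t\in T^\circ}\pi_t\le16\lceil\log(k+1)\rceil\,U\le32\,U\log k.\tag{10}$$

### 3.2 A covering program and its rounding

Fix an integer $\lambda$ with $4\le\lambda\le k$. A *kit* $K$ consists of a source $s\in T\cup\{r\}$, a number $c(K)$, numbers $p_K(t)\in[0,1]$, and a random arc set $H$, such that:

* $\mathbb E\,c(H)\le c(K)$;
* $H$ serves $t$ from $s$ with probability at least $p_K(t)$;
* $p_K(t)=0$ unless $s$ is a $\lambda$-parent of $t$.

For a finite family of kits and $S\subseteq T$, define
$$\mathrm{LP}(S)=\min\Big\{\sum_K\big(c(K)+U/k\big)x_K\ :\ x\ge0,\ \ \sum_Kp_K(t)\,x_K\ge1\ \text{ for all }t\in S\Big\}.$$
The term $U/k$ serves only to bound the number of samples drawn below.

**Proposition 7.** *In each of the following settings there is a family of kits for which $\mathrm{LP}(T)$ is feasible and $\mathbb E\,\mathrm{LP}(T^\circ)\le\beta U$, where the expectation is over the ranks.*

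*(a) $\lambda=2^{\lceil(\log\log k)^2\rceil}$ and $\beta=O(\log k/(\log\log k)^2)$.*

*(b) $\lambda=\lfloor\sqrt q\rfloor$ and $\beta=O(\log k/\log q)$.*

*Optimal primal and dual solutions of $\mathrm{LP}(T)$ can be found, and the kits sampled, within the time bound of the corresponding part of Theorem 1.*

We prove this in Sections 3.4 and 3.5. First we show how it implies Theorem 1. Put
$$\eta=1/\lfloor\log\lambda\rfloor,\qquad\tau=\lceil\ln(1/\eta)\rceil.$$

**Lemma 8.** *For any deadlines and ranks, an optimal solution $x$ of $\mathrm{LP}(T)$ can be rounded to a tree of expected value at most*
$$\tau\,\mathrm{LP}(T)+\eta\sum_{t\in T}\pi_t+O(\eta\log k)\sum_{t\in T}w_tL_t.$$

*Proof.* Independently for each kit $K$, draw $\lfloor\tau x_K\rfloor$ independent samples, and one more with probability $\tau x_K-\lfloor\tau x_K\rfloor$. A sample with source $s$ *covers* $t$ if $s$ is a $\lambda$-parent of $t$ and the sample serves $t$ from $s$. A terminal is uncovered with probability at most $\exp(-\tau\sum_Kp_K(t)x_K)\le\eta$.

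Buy the projections of all samples and of the fallback paths of all uncovered terminals. The expected cost is at most the first two terms of the bound.

To bound distances, define a *route* from each terminal. At a covered terminal $u$, the route hops to the last source of any sample covering $u$. At an uncovered terminal $u$, it follows the fallback path. Each hop from $u$ has length at most $6L_u$ and leads to a $2$-parent of $u$. So the route ends at $r$.

Fix a starting terminal $t$ and a deadline value. At most $1+\log_\lambda k$ hops start at covered terminals with this deadline, because each such hop either divides the rank by at least $\lambda$ or leaves this deadline for good.

To count fallback hops, divide the terminals with this deadline into at most $1+\log k$ *buckets* according to $\lfloor\log\operatorname{rk}\rfloor$. Every $2$-parent of a member of a bucket $J$ precedes all of $J$. Hence a route visits $J$ at most once.

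Consider the modified route from $t$ that ignores all samples whose source precedes all of $J$, using fallback paths where necessary. If the true route visits $u\in J$, then the modified route agrees with it up to $u$. Indeed, every source used up to that point is retained and is still the last choice, and uncovered terminals stay uncovered.

The member of $J$ on the modified route, if there is one, is determined by the retained samples. Whether that member is covered is determined by the ignored samples, which are independent of the retained ones. Thus the true route makes a fallback hop from $J$ with probability at most $\eta$.

The expected number of hops per deadline value is therefore at most $1+\log_\lambda k+\eta(1+\log k)=O(\eta\log k)$. The route meets only deadline values up to $L_t$, and these values sum to at most $2L_t$. So its expected length is $O(\eta\log k)L_t$. ∎

### 3.3 Finding the deadlines: proof of Theorem 1

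Let $\xi\ge0$ be an optimal dual solution of $\mathrm{LP}(T)$. Put
$$y_t=\tau\xi_t+\eta\pi_t,\qquad\alpha=\tau\beta+32\eta\log k.$$
By duality, $y(T)=\sum_{t\in T}y_t$ equals the sum of the first two terms in Lemma 8. The restriction of $\xi$ to $T^\circ$ is feasible for the dual of $\mathrm{LP}(T^\circ)$. So Proposition 7 and (10) give
$$\mathbb E\,y(T^\circ)\le\alpha U.\tag{11}$$
A large value of $y(T)$ thus points to terminals whose deadlines are too small. We use this in a random walk. Start with any deadline vector and repeat the following round, skipping any change that would not yield a deadline vector.

1. If $\sum_tw_tL_t>8U$, choose $t$ with probability proportional to $w_tL_t$, and lower $L_t$ by one step in $\mathcal L$.
2. Otherwise draw fresh ranks and compute $y$. If $y(T)\le64\alpha U$, stop and apply Lemma 8. If not, choose $t$ with probability proportional to $y_t$, and raise $L_t$ by one step.

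Let $\Psi$ be the sum over $t$ of the number of steps in $\mathcal L$ between $L_t$ and $L_t^*$. Initially $\Psi\le k(A+1)$.

In case 1, the terminals with $L_t\le L_t^*$ contribute at most $2U$ to the sum. So $\Psi$ decreases with probability at least $3/4$.

In case 2, inequality (11) gives $y(T^\circ)\le8\alpha U$ with probability at least $7/8$. Given this event, either we stop, or we choose a terminal outside $T^\circ$ with probability at least $7/8$. Raising the deadline of such a terminal decreases $\Psi$.

Each round therefore stops or decreases $\Psi$ by $1$ with probability at least $3/4$. Otherwise it increases $\Psi$ by at most $1$. Count stopping as a decrease by $1$. Then $\Psi\ge-1$ always, and its drift is at most $-1/2$. The expected number of rounds is at most $2k(A+1)+2$.

Abort after $k$ times this many rounds, and in that event return the trivial $k$-approximation. This happens with probability at most $1/k$, so it adds at most $\mathrm{OPT}$ to the expected value.

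If the walk stops, then $\tau\sum_Kx_K\le64\alpha k$, so the rounding is efficient. By Lemma 8, the expected value of the output is at most $64\alpha U+O(\eta\log k)\cdot8U=O(\alpha)\,\mathrm{OPT}$.

In setting (a), $\tau=O(\log\log\log k)$ and $\alpha=O(\rho(k))$. In setting (b), $\tau=O(\log\log q)$ and $\alpha=O(\log k\cdot\log\log q/\log q)$. This proves Theorem 1, given Proposition 7. ∎

### 3.4 Small kits: proof of Proposition 7(b)

Take one kit for each source $s$ and each set $S$ of at most $q$ terminals that have $s$ as a $\lambda$-parent. Its arc set is a cheapest one serving $S$ from $s$, if such a set exists, and $p_K$ is the indicator of $S$. The kits with source $r$ make $\mathrm{LP}(T)$ feasible.

**Value.** Use windows with $B=\lambda$. For $1\le i\le h$ and each $i$-window $W$, let $S_W=\{t\in W:i(t)=i\}$. By (9), $\mathbb E|S_W|\le2q$. Split $S_W$ into $\lceil|S_W|/q\rceil$ groups of size at most $q$. There are at most $3$ groups in expectation.

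By (8), each group gives a kit with source $s_W$ and cost at most $c(W)$. All these groups together partition $T^\circ$, so there are at most $k$ of them. By (7),
$$\mathbb E\,\mathrm{LP}(T^\circ)\le(6h+1)U=O(U\log k/\log q).$$

**Computation.** By the equivalence of separation and optimization [13], it suffices to separate over the dual. That is, given $\xi\ge0$ and $s$, we must maximize $\xi(S)-c(K)$ over the kits with source $s$.

We use color coding [1]. One can construct $2^{O(q)}\log k$ colorings $T\to\{1,\dots,q\}$ such that every set of at most $q$ terminals is colored injectively by at least one of them. For each coloring, add one sink per color to the state graph. With $\bar\xi=\max_t\xi_t$, add the following arcs:

* an arc of cost $\bar\xi$ from $(s,0)$ to every sink;
* for each $t$ that has $s$ as a $\lambda$-parent, an arc of cost $\bar\xi-\xi_t$ from each state serving $t$ to the sink of the color of $t$.

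An arborescence from $(s,0)$ to the $q$ sinks enters each sink exactly once. Its minimum cost is therefore $q\bar\xi$ minus the maximum of $\xi(S)-c(K)$ over injectively colored sets $S$. The Dreyfus–Wagner dynamic program [7], which also applies to digraphs, finds this minimum in time $3^q$ times a polynomial. ∎

### 3.5 Recursive kits: proof of Proposition 7(a)

Put
$$B=\lceil\log k\rceil,\qquad h=\lceil\log_B(k+1)\rceil,\qquad D=\lceil\log_B(h\lambda)\rceil,\qquad M=h+D.$$
Then $h=\Theta(\log k/\log\log k)$ and $D=O(\log\log k)$.

A *request* is an ordered pair $(a,a')$ of states such that $a'$ is reachable from $a$. We allow $a=a'$. Its cost is the cost of a cheapest $a$–$a'$ path.

A *refinement* of $(a,a')$ is a rooted tree with at most $4B$ arcs whose vertices are marked with states. Its root must be marked $a$, some vertex must be marked $a'$, and the marks on the ends of each arc must form a request.

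For a source $s$, build a tree $\mathcal T_s$ whose nodes alternate between requests and refinements.

* The root is the request $((s,0),(s,0))$, of depth $0$.
* A request of depth $d-1<M$ has one child for each of its refinements. These children have depth $d$.
* A refinement of depth $d$ has one child for each of its arcs. These children are requests, also of depth $d$.

Since $BM=O(\log^2k)$, this tree has quasi-polynomial size. Write $d(R)$ for the depth of a refinement node $R$.

Define a polytope $P_s$ as follows. It has a variable $z_v\ge0$ for each node $v$. It has a variable $f_{t,R}\ge0$ whenever $s$ is a $\lambda$-parent of $t$ and the refinement node $R$ contains a state serving $t$. The constraints are:

* $z_{\text{root}}=1$;
* the $z$-values of the children of a request of depth less than $M$ sum to its own $z$-value;
* each child of a refinement has the same $z$-value as that refinement;
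* for all $t$ and $v$, we have $\sum_Rf_{t,R}\le z_v$, where $R$ ranges over the subtree of $v$, including $v$.

For a point $K=(z,f)$ of $P_s$, put
$$c(K)=\sum_{v\text{ a request of depth }M}z_v\operatorname{cost}(v),\qquad p_K(t)=\frac12\sum_R\frac{f_{t,R}}{d(R)}.$$

**Lemma 9.** *Every point of $P_s$ defines a kit with source $s$.*

*Proof.* Discard the nodes with $z_v=0$ and sample from the root down. At a reached request of depth less than $M$, choose one child with probability proportional to $z$. At a reached refinement, continue independently at all children. Node $v$ is reached with probability $z_v$. Let $H$ be the union of cheapest paths for the reached requests of depth $M$. Then $\mathbb E\,c(H)\le c(K)$.

By induction from the bottom, $H$ contains an $a$–$a'$ path for every reached request $(a,a')$. By induction from the top, every state in a reached refinement is then reachable from $(s,0)$ in $H$.

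Fix $t$ with $p_K(t)>0$, and let
$$Z=\sum_R\frac{f_{t,R}}{z_R\,d(R)}\,\mathbf 1[R\text{ reached}].$$
Then $\mathbb EZ=2p_K(t)$, and $Z>0$ implies that $H$ serves $t$ from $s$.

Let $v$ be the lowest common ancestor of refinement nodes $R$ and $R'$. Both are reached with probability $z_Rz_{R'}/z_v$ if $v$ is a refinement, and with probability $0$ otherwise. There are $d(R)$ refinement nodes on the path from the root to $R$. Letting $v$ range over these, and using symmetry,
$$\mathbb EZ^2\ \le\ 2\sum_R\frac{f_{t,R}}{d(R)}\sum_v\frac1{z_v}\sum_{\substack{R'\text{ in the subtree of }v\\ d(R')\ge d(R)}}\frac{f_{t,R'}}{d(R')}\ \le\ 2\sum_R\frac{f_{t,R}}{d(R)}\cdot d(R)\cdot\frac1{d(R)}\ =\ 2\,\mathbb EZ.$$
Hence $\Pr[Z>0]\ge(\mathbb EZ)^2/\mathbb EZ^2\ge p_K(t)$. ∎

Our family of kits consists of the vertices of the polytopes $P_s$. Since $c(K)$ and $p_K$ are linear in $K$, separation over the dual of $\mathrm{LP}(T)$ is a linear program over each $P_s$. This gives the quasi-polynomial running time [13]. It remains to prove feasibility and the bound on the value.

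**Lemma 10.** *Let $H$ serve a nonempty set $S$ from $s$, where $s$ is a $\lambda$-parent of every $t\in S$. Let $d_t\in\{1,\dots,M\}$ satisfy $\sum_{t\in S}B^{-d_t}\le1$. Then the family contains a kit $K$ with $c(K)\le c(H)$ and $p_K(t)=1/(2d_t)$ for all $t\in S$.*

*Proof.* Take an arborescence in $H$ that serves $S$ from $s$. By pruning it and duplicating vertices, turn it into an ordered rooted tree $C$, marked with states, with these properties:

* the root is marked $(s,0)$ and has one child, and every vertex has at most two children;
* the leaves correspond bijectively to $S$, and the mark of leaf $t$ serves $t$;
* the arcs are requests of total cost at most $c(H)$.

From left to right, give the leaves consecutive half-open intervals of lengths $B^{-d_t}$ in $[0,1)$, starting at $0$. Let $Y_d$ be the set of leaves whose interval contains a multiple of $B^{-d}$. Then $Y_d\subseteq Y_{d+1}$, $1\le|Y_1|\le B$, and $t\in Y_{d_t}$.

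Let $C_d$ be the subtree of $C$ spanned by the root and $Y_d$, after suppressing its non-root vertices with only one child. The tree $C_1$ has fewer than $2B$ arcs, so it refines the root request.

Each arc of $C_d$ corresponds to a path in $C$. Each leaf outside $Y_d$ hangs from an interior vertex of exactly one such path. The leaves hanging from a given path form two runs of consecutive leaves, one on each side. Neither run meets $Y_d$, so each contains at most $B-1$ members of $Y_{d+1}$.

The part of $C_{d+1}$ formed by this path and its hanging branches therefore has at most $2B-1$ leaves and fewer than $4B$ arcs. It is a refinement of the arc. These refinements partition the arcs of $C_{d+1}$.

Set $z=1$ on the nodes of $\mathcal T_s$ given by these successive refinements. For each $t\in S$, set $f_{t,R}=1$ for one such refinement $R$ of depth $d_t$ that contains leaf $t$. Set all other variables to $0$. This is a $0/1$ point of $P_s$, and hence a vertex. Its cost is the total cost of the arcs of $C_M$, which is at most $c(H)$ by the triangle inequality. ∎

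Lemma 10 with $s=r$ and $|S|=1$ shows that $\mathrm{LP}(T)$ is feasible.

Now let $1\le i\le2h$, and let $W$ be an $i$-window. Let $S_W$ be the set of terminals $t\in W$ for which $\delta_t:=i-i(t)+1$ lies in $\{1,\dots,h\}$, and put $d_t=\delta_t+D$. By (9),
$$\mathbb E\sum_{t\in S_W}B^{-d_t}\le\sum_{\delta=1}^h2\lambda B^\delta B^{-\delta-D}\le2.$$
Each term $B^{-d_t}$ is at most $1/2$. So $S_W$ splits greedily into at most $1+2\sum_{t\in S_W}B^{-d_t}$ nonempty groups that each satisfy the inequality in Lemma 10. This is at most $5$ groups in expectation. By (8) and Lemma 10, each group gives a kit with source $s_W$ and cost at most $c(W)$.

Take all these kits, over all $i$ and $W$, with multiplicity. Each terminal of $T^\circ$ lies in exactly one group for each $\delta=1,\dots,h$. So there are at most $kh$ kits. By (7), their expected total cost in the linear program is at most
$$2h\cdot5\cdot2U+kh\cdot U/k=21hU.$$
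The total coverage of each terminal of $T^\circ$ is
$$\sum_{\delta=1}^h\frac1{2(\delta+D)}\ \ge\ \frac12\ln\frac{h+D+1}{D+1}\ =\ \Omega(\log\log k).$$
Dividing all multiplicities by this coverage gives a feasible solution. Hence
$$\mathbb E\,\mathrm{LP}(T^\circ)=O\!\left(\frac{hU}{\log\log k}\right)=O\!\left(\frac{U\log k}{(\log\log k)^2}\right).$$
This proves Proposition 7(a), and completes the proof of Theorem 1. ∎

## 4. What remains open

For polynomial time, our upper and lower bounds differ by a factor $\log\log k$. As a function of $n$ rather than $k$, the lower bound loses a factor $\log\log n$. That loss comes from the parameters of known Label Cover constructions: the proof in Section 2.5 would rule out the ratio $o(\rho(n))$ if (LC1) held with alphabets of size $\operatorname{poly}(1/\delta)$.
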